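\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\GL}{{\rm GL}}
\newcommand{\GamL}{{\rm \Gamma L}}
\newcommand{\Gal}{{\rm Gal}}

\newtheorem{theorem}{Theorem}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remk}{Remark}
\newtheorem*{defn}{Definition}

\begin{document}

\title[Affine groups and exceptional polynomials]{Solvable factors of affine groups and the classification of exceptional polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Factorizations of almost simple groups with a solvable factor have two classical applications, to monodromy groups of polynomials and to Burnside groups. In both, the affine primitive groups are left over, since they always have a solvable transitive subgroup. In this paper we determine explicitly the indecomposable polynomials of $p$-power degree in characteristic $p$ with an affine monodromy group. This completes the classification of exceptional polynomials over finite fields, a problem going back to Dickson, and it confirms the expectation that the known examples are the only ones. The main step shows that a point stabilizer has many factorizations with a common solvable factor. We also prove that almost all $p$-groups of class two are Burnside groups. By a recent theorem of Su and Xia, the same then holds for almost all finite groups.
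\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $G$ be a finite primitive permutation group with point stabilizer $H$. A subgroup $I$ is transitive precisely when $G=IH$, so the solvable transitive subgroups of $G$ correspond to factorizations with a solvable factor. For almost simple groups, these factorizations were described by Li and Xia \cite{LX}. Burness and Li \cite{BL} then found the smallest solvable factors and the exact factorizations. Their work extends a theorem of Guralnick and Saxl \cite[Theorem 3.1]{GS}, which treats the case where $I/O_p(I)$ is cyclic and was proved in order to study monodromy groups of polynomials. Its main application in \cite{BL} is to primitive groups with a nilpotent regular subgroup.

The group $G$ is \emph{affine} if it has an elementary abelian regular normal subgroup $V$. Here $G=VH$ is always a factorization with a solvable factor, so the existence of such a factor says nothing about $H$. Accordingly, the affine groups are left undetermined in both \cite{GS} and \cite[Theorem 4]{BL}. Our main aim is to settle this case for polynomials. We will also obtain an asymptotic solution of the problem on regular subgroups.

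Let $K$ be a perfect field of characteristic $p>0$ with algebraic closure $k$, and let $f\in K[X]$ have degree $n>1$ and nonzero derivative. The \emph{arithmetic} and \emph{geometric monodromy groups} of $f$ are the Galois groups $A$ and $G$ of $f(X)-t$ over $K(t)$ and $k(t)$, acting on the $n$ roots. The group $A$ is primitive if and only if $f$ is \emph{indecomposable}, meaning that it is not a composition of polynomials of smaller degree in $K[X]$. An inertia group at $t=\infty$ is a solvable transitive subgroup of $G$. Two polynomials are \emph{equivalent} over a field if one is obtained from the other by composing on both sides with polynomials of degree one over that field.

If $n$ is prime to $p$ then this inertia group is cyclic, and the classical theory applies. The difficulty lies with affine groups of degree $n=p^r$. To state our result we need two families of polynomials. Recall that a polynomial is \emph{additive} if it is a linear combination of the monomials $X^{p^i}$, and that the \emph{Dickson polynomial} $D_j$ is defined by $D_j(Y+Z,YZ)=Y^j+Z^j$.

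\begin{defn}
A polynomial is \emph{sub-additive} if it has the form $XN(X)^e$, where $e\geqs 1$ is prime to $p$, $N$ is monic and nonconstant, $N(0)\ne 0$ and $XN(X^e)$ is additive. For a power $s>1$ of $p$ and $a\in k^{\times}$, set
\[
M_{s,a}(X)=a^{s+1}X^{s^2}+X-aX\,D_{s-1}(aX^s+X-1,\,aX^{s+1}).
\]
\end{defn}

\begin{theorem}\label{t:main}
Let $K$ be a perfect field of characteristic $p$ and let $f\in K[X]$ be indecomposable of degree $n=p^r$, with $f'\ne 0$. Suppose the arithmetic monodromy group of $f$ is affine. Then the geometric monodromy group is $G=V{:}H$, where $V=C_p^r$, and one of the following holds:
\begin{itemize}
\item[{\rm (i)}] $H$ is cyclic and $f$ is equivalent over $K$ to a sub-additive polynomial.
\item[{\rm (ii)}] $n=s^2$, $H$ is dihedral of order $2(s+1)$ and $f$ is equivalent over $K$ to $M_{s,a}$ for some $a\in K^{\times}$.
\item[{\rm (iii)}] $G$ is $2$-transitive and $f$ is equivalent over $k$ to
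\[
X^n+X^{n-1}+\sum_{j=1}^{r-1}c_jX^{n-p^j}
\]
for some $c_j\in k$.
\end{itemize}
Conversely, each of these polynomials has a geometric monodromy group of the stated form.
\end{theorem}

\begin{remk}\label{r:1}
Theorem \ref{t:main} calls for a few comments.
\begin{itemize}
\item[{\rm (a)}] In (iii) we will see that $H$ contains a Singer cycle. By a theorem of Kantor \cite{Kantor}, it follows that $\GL_m(s)\leqs H\leqs \GamL_m(s)$ for some $m,s$ with $s^m=n$.
\item[{\rm (b)}] What is new is that the list is complete. Sub-additive polynomials were studied by Dickson \cite{Dickson} and Cohen \cite{Cohen}. Examples with a dihedral stabilizer were discovered by Guralnick and M\"uller \cite{GM}; see \cite{Zieve} for these and their analogues in characteristic $2$. The formula for $M_{s,a}$ covers all characteristics at once. The polynomials in (iii) come from equations of the kind studied by Abhyankar \cite{Abh}.
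\item[{\rm (c)}] The proof does not use the classification of finite simple groups.
\end{itemize}
\end{remk}

Now take $K=\F_q$. A polynomial in $K[X]$ is \emph{exceptional} if it permutes infinitely many finite extensions of $K$. The study of these polynomials began with Dickson's thesis \cite{Dickson} of 1896. Their importance comes from the Weil bound, which implies that every permutation polynomial of degree $n$ over $\F_q$ is exceptional once $q$ is large compared with $n$.

A composition is exceptional if and only if its components are, so one may assume that $f$ is indecomposable. Using factorizations of almost simple groups, Fried, Guralnick and Saxl \cite{FGS} proved that an indecomposable exceptional polynomial with $f'\ne0$ is of one of three types:
\begin{itemize}
\item[{\rm I.}] $n$ is a prime different from $p$;
\item[{\rm II.}] $n$ is a power of $p$ and $A$ is affine;
\item[{\rm III.}] $p\in\{2,3\}$, $n=s(s-1)/2$ and $A$ has socle ${\rm PSL}_2(s)$, where $s=p^b$ with $b\geqs 3$ odd.
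\end{itemize}
The polynomials of Type I are equivalent to monomials or Dickson polynomials. Those of Type III were completely determined by Guralnick and Zieve \cite{GZ} and by Guralnick, Rosenberg and Zieve \cite{GRZ}. For Type II there are partial results in \cite{GM}, and it has been expected that no examples exist beyond the known ones (see \cite{Zieve}). As far as we know, this has remained open. Theorem \ref{t:main} allows us to prove it, and hence to finish the classification.

\begin{theorem}\label{t:exc}
A nonconstant polynomial over $K=\F_q$ is exceptional if and only if it is a composition of polynomials in $K[X]$, each of which has degree one, or equals $X^p$, or is listed in Table $\ref{tab}$.
\end{theorem}

\begin{table}[h]
\[
\begin{array}{clll}\hline
\mbox{Case} & \mbox{Polynomial} & \mbox{Degree} & \mbox{Conditions}\\ \hline
1 & X^{\ell} & \ell & \mbox{$\ell\ne p$ prime, $\ell\nmid q-1$}\\
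2 & D_{\ell}(X,a) & \ell & \mbox{$\ell\ne p$ prime, $\ell\nmid q^2-1$, $a\in K^{\times}$}\\
3 & XN(X)^e & p^r & \mbox{sub-additive, $N$ has no root in $K$}\\
4 & M_{s,a} & s^2 & \mbox{$a\in K^{\times}$ is not an $(s-1)$-th power in $K$}\\
5 & \mbox{see \cite{GRZ,GZ}} & s(s-1)/2 & \mbox{exceptional of Type III}\\ \hline
\end{array}
\]
\caption{The exceptional polynomials in Theorem \ref{t:exc}}
\label{tab}
\end{table}

Ritt \cite{Ritt} showed that an indecomposable complex polynomial with a solvable monodromy group has degree $4$, or is equivalent to a monomial or a Chebyshev polynomial. We obtain the counterpart for degrees divisible by the characteristic.

\begin{corol}\label{c:ritt}
Let $f\in k[X]$ be indecomposable over $k$, with $f'\ne 0$ and degree divisible by $p$. Then $G$ is solvable if and only if $f$ is equivalent to a sub-additive polynomial, to some $M_{s,a}$, or to $X^9+X^8+cX^6$ with $p=3$ and $c\in k$.
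\end{corol}

Our second topic is regular subgroups. A finite group $R$ is a \emph{B-group}, or Burnside group, if every primitive group with a regular subgroup isomorphic to $R$ is $2$-transitive. We refer to \cite{BL,Wildon} for the long history of the problem of finding the B-groups. For almost all integers $m$, every group of order $m$ is a B-group, since the only primitive groups of degree $m$ are $A_m$ and $S_m$ \cite{CNT}. However, these integers exclude the prime powers, where groups are most numerous. For prime powers, the groups of order $p^4$ have recently been handled by Herbig \cite{Herbig}.

The description of nilpotent groups in \cite[Theorem 5]{BL} sets aside the regular subgroups of affine groups, and this is a large class. For example, if $R$ is a $2$-group whose Frattini subgroup is central and elementary abelian, then its multiplication can be written as $(u,z)(u',z')=(u+u',z+z'+\beta(u,u'))$ with $\beta$ bilinear over $\F_2$. So the regular action of $R$ is by affine maps.

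Higman \cite{Higman} proved that there are at least $p^{\frac{2}{27}n^3-O(n^2)}$ groups of order $p^n$ and class at most two. We show that very few of them fail to be B-groups. Groups are always counted up to isomorphism.

\begin{theorem}\label{t:B}
There is a constant $\delta>0$ with the following property. For each prime $p$ and all sufficiently large $n$, at most $p^{(\frac{2}{27}-\delta)n^3}$ groups of order $p^n$ and class at most two are not B-groups.
\end{theorem}

In a recent preprint, Su and Xia \cite{SX} prove that almost all finite groups are $2$-groups of class two. That is, the proportion of such groups among the groups of order at most $m$ tends to $1$. We use their theorem only for the following consequence.

\begin{corol}\label{c:B}
The proportion of B-groups among the groups of order at most $m$ tends to $1$ as $m\to\infty$.
\end{corol}

We write $\mu_e$ for the group of $e$-th roots of unity in $k$ and we put $\wp(z)=z^p-z$. The notation $V{:}H$ indicates a split extension, and $R'$ and $\Phi(R)$ are the derived and Frattini subgroups of $R$. Groups act on the left. Basic facts on function fields can be found in \cite{Stich}.

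Theorem \ref{t:main} is proved in Section \ref{s:main}. The idea is that, because $k(X)$ has genus zero, the single factorization $G=IH$ yields a factorization $H=CH_{\chi}$ for every vector $\chi$ of the dual module $V^*$, always with the same solvable factor $C$. We deduce Theorem \ref{t:exc} and Corollary \ref{c:ritt} in Section \ref{s:exc}. Section \ref{s:B} can be read independently, and it contains the proofs of Theorem \ref{t:B} and Corollary \ref{c:B}.

\section{Proof of Theorem \ref{t:main}}\label{s:main}

Let $f$ be as in Theorem \ref{t:main}, let $x$ be transcendental over $k$ and put $t=f(x)$. Let $\Omega$ be the Galois closure of $k(x)/k(t)$. Since $K$ is perfect, $\Omega/K(t)$ is Galois, and its Galois group induces $A$ on the roots of $f(X)-t$. Set
\[
G=\Gal(\Omega/k(t)),\qquad H=\Gal(\Omega/k(x)),\qquad \Gamma=\Gal(\Omega/K(x)).
\]
The socle $V$ of $A$ is its unique minimal normal subgroup, so $V\leqs G$ and $G=V{:}H$. The group $\Gamma$ normalizes $V$ and $H$. It acts irreducibly on $V$, and hence on $V^*={\rm Hom}(V,\F_p)$, while $H$ acts faithfully on both.

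Let $E$ be the fixed field of $V$ and identify $H$ with $\Gal(E/k(t))$. A place of a field between $k(t)$ and $\Omega$ will be called \emph{infinite} if it is a pole of $t$. We will use the following observation more than once: if $\wp(h)$ has at most simple poles in a function field containing $h$, then $h\in k$. Indeed, a pole of $h$ is a pole of $\wp(h)$ of order at least $p$.

\subsection{Factorizations of the point stabilizer}\label{ss:fact}

Let $0\ne\chi\in V^*$, let $H_{\chi}$ be its stabilizer in $H$ and let $E_{\chi}$ be the fixed field of $VH_{\chi}$. We extend $\chi$ to a homomorphism $VH_{\chi}\to\F_p$ which is trivial on $H_{\chi}$. The fixed field $\Omega_{\chi}$ of its kernel is a cyclic extension of $E_{\chi}$ of degree $p$.

\begin{prop}\label{p:key}
The field $E_{\chi}$ has exactly one infinite place. Moreover, there exists $z\in\Omega_{\chi}$ such that
\begin{itemize}
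\item[{\rm (i)}] $v(z)=z+\chi(v)$ for all $v\in V$; and
\item[{\rm (ii)}] the element $y=\wp(z)$ satisfies $E_{\chi}=k(y)$ and $t\in k[y]$.
\end{itemize}
These conditions determine $z$ up to the addition of an arbitrary element of $k$.
\end{prop}

\begin{proof}
We first compare genera by means of the Tate module, a device familiar from \cite{Gur,KR}.

\medskip
\noindent\textbf{Claim.} \emph{The fields $\Omega_{\chi}$ and $E_{\chi}$ have the same genus.}
\medskip

Fix a prime $\ell\ne p$ and let $T$ be the $\ell$-adic Tate module of the Jacobian of $\Omega$, tensored with $\overline{\mathbb{Q}}_{\ell}$. For each $J\leqs G$, the dimension of the fixed space $T^J$ is twice the genus of the fixed field of $J$. In particular, $T^H=0$.

Let $\omega\in\overline{\mathbb{Q}}_{\ell}$ be a primitive $p$-th root of unity and write $T=\bigoplus_{\psi\in V^*}T_{\psi}$, where $v\in V$ acts on $T_{\psi}$ as the scalar $\omega^{\psi(v)}$. Suppose $H_{\psi}$ fixes $\tau\in T_{\psi}$. Then $\sum_{h\in H/H_{\psi}}h\tau$ lies in $T^H=0$, and its terms lie in distinct summands. Therefore
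\begin{equation}\label{e:tate}
(T_{\psi})^{H_{\psi}}=0\quad\mbox{for all $\psi\in V^*$.}
\end{equation}
The fixed space of $\Gal(\Omega/\Omega_{\chi})$ on $T$ is $\bigoplus_{i\in\F_p}(T_{i\chi})^{H_{\chi}}$. Since $H_{i\chi}=H_{\chi}$ for $i\ne0$, only the term $(T_0)^{H_{\chi}}=T^{VH_{\chi}}$ survives. The claim follows.

\medskip
\noindent\textbf{Claim.} \emph{Every infinite place of $E_{\chi}$ ramifies in $\Omega_{\chi}$.}
\medskip

Let $I\leqs G$ be the inertia group of any infinite place of $\Omega$. As $k(x)$ has just one infinite place, we have $G=IH$. Thus $I$ is transitive on $V$ in the affine action, where $vh\in G$ acts by $u\mapsto v+h(u)$. The functions $\varepsilon_{\psi}(u)=\omega^{\psi(u)}$ on $V$, with $\psi\in V^*$, are linearly independent, and
\[
\varepsilon_{\chi}\circ(vh)=\omega^{\chi(v)}\varepsilon_{h^{-1}\chi}.
\]
The function $\sum_{g\in I}\varepsilon_{\chi}\circ g$ is $I$-invariant, so it is a multiple of $\varepsilon_0$. Taking the coefficient of $\varepsilon_{\chi}$ gives
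\[
\sum_{g\in I\cap VH_{\chi}}\omega^{\chi(g)}=0.
\]
Hence $\chi$ is nontrivial on $I\cap VH_{\chi}$, which is the inertia group of our place in $\Omega/E_{\chi}$. This proves the claim.

\medskip

Let $g_{\chi}$ be the common genus. Each ramified place $Q$ in the Artin--Schreier extension $\Omega_{\chi}/E_{\chi}$ has different exponent $(p-1)(m_Q+1)$, where $m_Q\geqs1$ is the reduced pole order (see \cite[Proposition 3.7.8]{Stich}). So the Riemann--Hurwitz formula becomes
\[
2-2g_{\chi}=\sum_Q(m_Q+1).
\]
The sum is nonempty by the second claim. Therefore $g_{\chi}=0$, just one place $Q$ ramifies, and $m_Q=1$. By the second claim again, $Q$ is the only infinite place of $E_{\chi}$.

Choose $z\in\Omega_{\chi}$ satisfying (i). Since $E_{\chi}$ is rational, partial fractions allow us to adjust $z$ by an element of $E_{\chi}$ so that each pole of $y=\wp(z)$ has order prime to $p$. Then $y$ has a simple pole at $Q$ and no other pole, which gives (ii). Finally, two choices of $z$ differ by some $h\in E_{\chi}$ such that $\wp(h)$ has at most a simple pole, so $h\in k$.
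\end{proof}

Fix an infinite place $P$ of $E$. Let $C\leqs H$ be its stabilizer, which is also its inertia group, and put $e=|C|$.

\begin{lem}\label{l:fact}
For every nonzero $\chi\in V^*$, we have an exact factorization $H=CH_{\chi}$. The group $C$ is cyclic of order prime to $p$.
\end{lem}

\begin{proof}
By Proposition \ref{p:key}, $H_{\chi}$ is transitive on the infinite places of $E$, so $H=CH_{\chi}$. Thus $C$ and $H$ have the same orbits on $V^*$. If $D$ is the stabilizer of $P$ in $\Gamma$, then $\Gamma=HD$ and $D$ normalizes $C$.

Let $J\ne1$ be a characteristic subgroup of $C$. Its fixed space on $V^*$ is invariant under $C$, and therefore under $H$. It is also invariant under $D$, so it is a proper $\Gamma$-submodule and must be zero. A $p$-group has nonzero fixed vectors, whence $O_p(C)=1$. So $C$ is a tame inertia group and it is cyclic of order prime to $p$. Now every subgroup of $C$ is characteristic, and we conclude that $C\cap H_{\chi}=1$.
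\end{proof}

\begin{lem}\label{l:add}
Suppose $e>1$. For each nonzero $\chi\in V^*$, there is a unique $z=z_{\chi}$ as in Proposition $\ref{p:key}$ with $\sum_{h\in H/H_{\chi}}h(z)=0$. Put $z_0=0$ and $y_{\chi}=\wp(z_{\chi})$. Then the following hold:
\begin{itemize}
\item[{\rm (i)}] If $\chi\ne0$, then $y_{\chi}$ has a simple pole at each infinite place of $E$, and no other pole.
\item[{\rm (ii)}] $\sigma(z_{\chi})=z_{\sigma\chi}$ and $z_{\chi+\psi}=z_{\chi}+z_{\psi}$ for all $\sigma\in\Gamma$ and $\chi,\psi\in V^*$.
\end{itemize}
\end{lem}

\begin{proof}
Take $z$ and $y$ as in Proposition \ref{p:key}. Since $t$ is a polynomial in $y$ of degree $e\geqs2$, the trace of $y$ from $E_{\chi}$ to $k(t)$ is constant. This trace is $\wp(\sum_{h\in H/H_{\chi}}h(z))$, so the inner sum is constant too. It has $e$ terms and $p\nmid e$, so there is just one way to make it vanish by adding a constant to $z$.

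Every conjugate of $C$ meets $H_{\chi}$ trivially by Lemma \ref{l:fact}. So $E/E_{\chi}$ is unramified at the infinite places, and (i) follows. The first identity in (ii) holds by uniqueness. For the second, put $d=z_{\chi}+z_{\psi}-z_{\chi+\psi}$. Then $V$ fixes $d$, and $\wp(d)$ has at most simple poles in $E$ by (i). Hence $d\in k$. Since $C$ is a transversal for the stabilizer of every nonzero vector, we get $ed=\sum_{\gamma\in C}\gamma(d)=0$, so $d=0$.
\end{proof}

Continue to assume $e>1$. By Lemma \ref{l:add},
\[
\Lambda=\{y_{\chi}\,:\,\chi\in V^*\}
\]
is an additive subgroup of $E$ which is isomorphic to $V^*$ as a $\Gamma$-module. Fix a uniformizer $\pi$ at $P$. If $y\in E$ has at most a simple pole at $P$, let $\lambda(y)\in k$ be the value of $\pi y$ at $P$. As $C$ is tame, there is an isomorphism $\theta:C\to\mu_e$ with
\[
\lambda(\gamma y)=\theta(\gamma)\lambda(y)\quad\mbox{for all $\gamma\in C$.}
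\]
The map $\lambda$ is injective on $\Lambda$ by Lemma \ref{l:add}(i), and we use it to transfer the action of $H$ to $U=\lambda(\Lambda)$. Thus $U\subseteq k$ is a vector space over the finite field $F=\F_p(\mu_e)$. The group $H$ acts on $U$ faithfully and additively, and its orbits are the sets $u\mu_e$. If $\dim_FU=1$, we rescale $\pi$ so that $U=F$.

\begin{prop}\label{p:tri}
One of the following holds:
\begin{itemize}
\item[{\rm (a)}] $H=C$.
\item[{\rm (b)}] $e>1$, $U=F$ and $C$ is a proper normal subgroup of $H$.
\item[{\rm (c)}] $e=n-1>1$ and $U=F$.
\end{itemize}
\end{prop}

\begin{proof}
If $e=1$ then $H$ fixes every vector of $V^*$, so (a) holds. Assume $e>1$ and let $h\in H$. For each nonzero $u\in U$ we have $h(u)=\zeta_uu$ with $\zeta_u\in\mu_e$. If $u$ and $u'$ are linearly independent over $F$, then additivity gives $\zeta_u=\zeta_{u+u'}=\zeta_{u'}$. So if $\dim_FU\geqs2$, then $h$ is a scalar in $\mu_e$ and (a) holds.

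We may now assume $U=F$ and $\mu_e\ne F^{\times}$. A theorem of Carlitz and McConnel \cite{McC} states that if all the difference quotients $(h(u)-h(u'))/(u-u')$ of a map $h:F\to F$ lie in a given proper subgroup of $F^{\times}$, then $h(u)=\zeta u^{p^j}+\zeta'$ for some $j$ and $\zeta,\zeta'\in F$. This applies to each $h\in H$, with $\zeta'=0$. Hence $H$ normalizes $C$, so (a) or (b) holds.
\end{proof}

We take the three cases in turn.

\subsection{Cyclic stabilizers}\label{ss:cyc}

Let $S=XN(X)^e$ be sub-additive and put $L=XN(X^e)$, so that $S(X^e)=L(X)^e$. The roots of $L$ are distinct and form a $\mu_e$-invariant additive group $B$. If we write $x=v^e$, then the Galois closure of $k(x)/k(S(x))$ is $k(v)$, with group
\begin{equation}\label{e:sub}
B{:}\mu_e=\{v\mapsto\zeta v+b\,:\,\zeta\in\mu_e,\ b\in B\}.
\end{equation}
This is the converse statement for Theorem \ref{t:main}(i).

\begin{prop}\label{p:cyc}
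If $H=C$, then $f$ is equivalent over $K$ to a sub-additive polynomial.
\end{prop}

\begin{proof}
Here $H_{\chi}=1$ for $\chi\ne0$, so $T_{\chi}=0$ by \eqref{e:tate}. Also $E=E_{\chi}$ is rational, so $T_0=0$. Thus $\Omega$ has genus zero. The inertia group of an infinite place of $\Omega$ has order divisible by both $n$ and $e$, so it is $G$. We can therefore write $\Omega=k(v)$, with $G$ acting by affine substitutions in $v$. After translating $v$, the group $G$ has the form \eqref{e:sub} with $H=\mu_e$.

The additive polynomial $L=\prod_{b\in B}(X-b)$ has the form $XN(X^e)$, and we have $k(x)=k(v^e)$ and $k(t)=k(L(v)^e)$. Comparing poles, we see that $f$ is equivalent over $k$ to $S=XN(X)^e$.

If $e=1$ then $f-f(0)$ is additive and we are done. If $e>1$ then $S'=N(0)N^{e-1}$. So $0$ is the only finite critical value of $S$, and it is also the only simple root of $S$. The corresponding value and point for $f$ are fixed by $\Gal(k/K)$, so they lie in $K$. Moving both to $0$ and making $f$ monic, we obtain $f=XN_1(X)^e$, where $N_1$ is the monic scalar multiple of $N(\nu X)$ for some $\nu\in k^{\times}$. Then $XN_1(X^e)$ is additive, and $N_1\in K[X]$ because it is determined by $f$.
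\end{proof}

\subsection{Dihedral stabilizers}\label{ss:dih}

We start with the identity which produces $M_{s,a}$.

\begin{lem}\label{l:id}
Let $\alpha,\beta$ lie in an extension of $k$, and put $w=\beta^s-\alpha$ and $w'=\alpha^s-\beta$. Suppose $ww'=c\in k^{\times}$ and set $a=c^{s-1}$. Then
\[
w^{s+1}+(w')^{s+1}+c^s+c=c\,M_{s,a}(\alpha\beta/c).
\]
\end{lem}

\begin{proof}
Put $\xi=\alpha\beta$ and $m=\alpha^{s+1}+\beta^{s+1}$. The equation $ww'=c$ says that $m=\xi^s+\xi-c$. Now
\[
w^{s+1}=(\beta^{s^2}-\alpha^s)(\beta^s-\alpha)=\beta^{s(s+1)}+\alpha^{s+1}-\xi^s-\xi\beta^{(s+1)(s-1)}.
\]
Adding the same expression with $\alpha$ and $\beta$ interchanged gives
\begin{align*}
w^{s+1}+(w')^{s+1}&=m^s+m-2\xi^s-\xi D_{s-1}(m,\xi^{s+1})\\
&=\xi^{s^2}+\xi-\xi D_{s-1}(\xi^s+\xi-c,\xi^{s+1})-c^s-c.
\end{align*}
Now substitute $\xi=cX$ and use $D_{s-1}(cY,c^2Z)=c^{s-1}D_{s-1}(Y,Z)$.
\end{proof}

\begin{prop}\label{p:dih}
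In case {\rm (b)} of Proposition $\ref{p:tri}$, part {\rm (ii)} of Theorem $\ref{t:main}$ holds.
\end{prop}

\begin{proof}
Since $\mu_e$ spans $F$ over $\F_p$, the group $H$ acts semilinearly on $U=F$. An element of $H$ which centralizes $C$ is a scalar, and it lies in $C$ because the orbit of $1$ is $\mu_e$.

\medskip
\noindent\textbf{Claim.} \emph{We have $n=s^2$, $e=s+1$ and $E=k(w)$. Moreover, $H$ is dihedral of order $2e$ and}
\begin{equation}\label{e:lambda}
\Lambda=\{y(u)=uw+u^sw'\,:\,u\in F\},\quad\mbox{\emph{where} } ww'=c\in k^{\times}.
\end{equation}

The infinite places of $E$ are the $hP$ with $h\in H/C$. Each is fixed by $C$, and $C$ acts on the coefficient of a simple pole at $hP$ through the character $\gamma\mapsto\theta(h^{-1}\gamma h)$. These characters are distinct, since $C$ is self-centralizing in $H$. Take $y\in\Lambda$ with $\lambda(y)=1$ and set
\[
w=\frac1e\sum_{\gamma\in C}\theta(\gamma)^{-1}\gamma(y).
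\]
By orthogonality of characters, $w$ has a simple pole at $P$, with $\lambda(w)=1$, and no other pole. Hence $E=k(w)$.

As $\gamma(w)=\theta(\gamma)w$, the group $C$ fixes only two places of $E$, namely the zero and the pole of $w$. So these are the infinite places and $|H:C|=2$. Every element outside $C$ interchanges them, and therefore inverts $C$.

It follows that $n=s^2$ and that $H=C\langle\rho\rangle$, where $\rho$ acts on $F$ by $u\mapsto u^s$. Since $\rho$ inverts $C$, we see that $e$ divides $s+1$. Since $\rho$ preserves each set $u\mu_e$, we have $u^{s-1}\in\mu_e$ for all $u\in F^{\times}$, so $e=s+1$. Put $w'=\rho(w)$, which has the form $c/w$ with $c\in k^{\times}$. Each element of $\Lambda$ is a linear combination of $w$, $w'$ and $1$, and the constant term vanishes because the sum of its images under $C$ is zero. If the coefficient of $w$ is $u$, then applying $\rho$ shows that the coefficient of $w'$ is $u^s$. This proves the claim.

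\medskip

Write $s=p^b$ and put $z(u)=z_{\chi}$, where $y_{\chi}=y(u)$. The map $z:F\to\Omega$ is additive by Lemma \ref{l:add}, so there are unique $\alpha_i\in\Omega$, indexed modulo $2b$, with
\begin{equation}\label{e:z}
z(u)=\sum_{i=0}^{2b-1}\alpha_iu^{p^i}.
\end{equation}
The equation $\wp(z(u))=y(u)$ says that $\alpha_{i-1}^p-\alpha_i$ equals $w$ for $i=0$, equals $w'$ for $i=b$, and vanishes otherwise. Setting $\alpha=\alpha_0$ and $\beta=\alpha_b$, we obtain
\begin{equation}\label{e:ab}
\beta^s-\alpha=w,\qquad \alpha^s-\beta=w'.
\end{equation}

Next we determine the action of $\Gamma$. From $\rho(z(u))=z(u^s)$ we see that $\rho$ interchanges $\alpha$ and $\beta$. Any $\sigma\in\Gamma$ preserves $\Lambda$ and normalizes $C$, which is the only cyclic subgroup of order $s+1$ in $H$. So $\sigma$ permutes the two eigenspaces $kw$ and $kw'$ of $C$ on the span of $\Lambda$. Suppose it fixes both. Since $\sigma(w+w')\in\Lambda$, we have $\sigma(w)=\nu w$ and $\sigma(w')=\nu^sw'$ for some $\nu\in F^{\times}$. Then $\sigma(z(u))=z(\nu\sigma(u))$, and \eqref{e:z} gives $\sigma(\alpha)=\nu\alpha$ and $\sigma(\beta)=\nu^s\beta$.

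Composing with $\rho$ where necessary, we deduce that every element of $\Gamma$ multiplies $c$ and $\alpha\beta$ by the same element $\nu^{s+1}$ of $\F_s^{\times}$. Therefore
\[
a=c^{s-1}\in K,\qquad x_1=\alpha\beta/c\in K(x).
\]
The function $w^{s+1}+(w')^{s+1}$ is $H$-invariant, it has degree $|H|$ and its poles are infinite. So it is a polynomial of degree one in $t$. By Lemma \ref{l:id}, we get $M_{s,a}(x_1)=\kappa f(x)+\kappa'$ with $\kappa\in k^{\times}$ and $\kappa'\in k$. Comparing degrees and poles shows that $x_1$ is a polynomial of degree one in $x$. Its coefficients lie in $K$, and hence so do $\kappa$ and $\kappa'$.
\end{proof}

\begin{prop}\label{p:dih2}
Let $a\in K^{\times}$. Then $M_{s,a}$ satisfies the hypotheses of Theorem $\ref{t:main}$, with $H$ dihedral of order $2(s+1)$. The group $\Lambda$ is given by \eqref{e:lambda}, where $c^{s-1}=a$.
\end{prop}

\begin{proof}
We reverse the construction. Choose $c$ with $c^{s-1}=a$ and put $F=\F_{s^2}$, $E=k(w)$ and $w'=c/w$. Let $\Omega=E(\alpha,\beta)$, where $(\alpha,\beta)$ is one of the $s^2$ solutions of \eqref{e:ab}. Define $z(u)$ by \eqref{e:z}, with $\alpha_i=\alpha^{p^i}$ and $\alpha_{b+i}=\beta^{p^i}$ for $0\leqs i<b$.

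The elements $z(u)$ generate $\Omega$ over $E$, and $\wp(z(u))=y(u)$ has simple poles if $u\ne0$. By Artin--Schreier theory, $\Omega/E$ is Galois of degree $s^2$, with group $V$ dual to $\{y(u):u\in F\}$. In particular, all solutions of \eqref{e:ab} are conjugate over $E$. So the substitutions
\[
(\alpha,\beta)\mapsto(\zeta\alpha,\zeta^{-1}\beta)\quad(\zeta\in\mu_{s+1}),\qquad(\alpha,\beta)\mapsto(\beta,\alpha)
\]
define automorphisms of $\Omega$. They generate a dihedral group $H$, which acts faithfully on $E$ and on $V$. It is irreducible on $V$, since $\F_p(\mu_{s+1})=F$.

The fixed field of $V{:}H$ is $k(w^{s+1}+(w')^{s+1})$. By Lemma \ref{l:id}, $k(\alpha\beta)$ has degree $s^2$ over it, so $k(\alpha\beta)$ is the fixed field of $H$. Thus the primitive group $V{:}H$ is the geometric monodromy group of $M_{s,a}$, and its socle $V$ is normal in the arithmetic monodromy group. Finally, if $u\ne0$ then $z(u)$ is fixed by the stabilizer of $y(u)$ in $H$. This stabilizer has order $2$, and its fixed field in $E$ is $k(y(u))$. The sum of the $H$-conjugates of $z(u)$ is zero, so the $z(u)$ are the elements described in Lemma \ref{l:add}.
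\end{proof}

\subsection{Transitive stabilizers}\label{ss:trans}

The calculation in the last case is a form of Ore's duality for additive polynomials \cite{Ore}.

\begin{prop}\label{p:trans}
In case {\rm (c)} of Proposition $\ref{p:tri}$, part {\rm (iii)} of Theorem $\ref{t:main}$ holds. Conversely, each polynomial in part {\rm (iii)} has a $2$-transitive affine geometric monodromy group.
\end{prop}

\begin{proof}
Here $C$ is a Singer cycle, so $G$ is $2$-transitive. By Proposition \ref{p:key}, the single orbit $\Lambda\setminus\{0\}$ is the set of roots of $g(Y)-t$ for some $g\in k[Y]$. As $\Lambda$ is a group, a linear change of $t$ over $k$ gives
\[
\mathcal{L}(Y):=\prod_{y\in\Lambda}(Y-y)=Y^{p^r}+\sum_{i=1}^{r-1}a_iY^{p^i}-tY,\qquad a_i\in k.
\]
The additive map $y_{\chi}\mapsto z_{\chi}$ is induced by a unique polynomial $Z=\sum_{i=0}^{r-1}\xi_iY^{p^i}\in\Omega[Y]$. By uniqueness, $H$ fixes each $\xi_i$. No nontrivial element of $V$ fixes them all, so $k(x)=k(t,\xi_0,\ldots,\xi_{r-1})$.

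The nonzero polynomial $Z^p-Z-Y$ vanishes on $\Lambda$ and has degree at most $n$, so it equals $\xi_{r-1}^p\mathcal{L}$. Write $\xi_{r-1}=u^{p^{r-1}}$, with $u\ne0$ in an algebraic closure of $\Omega$. Comparing coefficients yields
\[
\xi_{i-1}^p=\xi_i+a_iu^n\quad(1\leqs i<r),\qquad\xi_0+1=tu^n.
\]
By downward induction we get $\xi_i=L_i(u)^{p^i}$, where $L_{r-1}=Y$ and $L_{i-1}=L_i+a_i^{1/p^i}Y^{p^{r-i}}$. Hence
\begin{equation}\label{e:rec}
t=\frac{1+L_0(u)}{u^n},\qquad L_0=Y+\sum_{j=1}^{r-1}c_jY^{p^j},\quad c_j\in k.
\end{equation}
Thus $k(x)\subseteq k(u)$, and equality holds because both fields have degree $n$ over $k(t)$. Now \eqref{e:rec} expresses $t$ as a polynomial of the required form in $1/u$. This generator has the same pole as $x$, so it is a polynomial of degree one in $x$.

Conversely, take any polynomial $f$ as in part (iii) and define $L_0$ as in \eqref{e:rec}. The reciprocals of the roots of $f(X)-t$ are the roots of $tY^n-L_0(Y)-1$. They form a coset of the group $W$ of roots of $tY^n-L_0(Y)$, so $G\leqs{\rm AGL}(W)$. The equation satisfied by the nonzero elements $u\in W$ expresses $t$ as a polynomial of degree $n-1$ in $1/u$. Therefore $G$ is transitive on $W\setminus\{0\}$, and $k(t,W)/k(t)$ is tamely ramified at infinity. But $f$ is wildly ramified there. So $G$ contains a nontrivial translation, and hence all the translations.
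\end{proof}

The three cases of Proposition \ref{p:tri} have now been treated, and Theorem \ref{t:main} is proved.

\section{Proof of Theorem \ref{t:exc}}\label{s:exc}

Let $K=\F_q$ and keep the notation of Section \ref{s:main}. We use the standard criterion (see \cite{FGS}): a polynomial $f$ with $f'\ne0$ is exceptional if and only if $\{x\}$ is the only $\Gamma$-invariant orbit of $H$ on the roots of $f(X)-t$. If $G=V{:}H$ with $V$ normal in $A$, this says that no $H$-orbit on $V\setminus\{0\}$ is $\Gamma$-invariant.

Here $V$ may be replaced by $V^*$. To see this, note that the group induced by $\Gamma$ on $V$ is generated by $H$ and one further element $\sigma$, because $K$ is finite. The number of $\Gamma$-invariant $H$-orbits on either module is the average number of fixed vectors of the elements of $\sigma H$. A linear map fixes equally many vectors in $V$ and $V^*$, so the two numbers agree.

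\begin{prop}\label{p:exc}
A sub-additive polynomial $XN(X)^e\in K[X]$ is exceptional if and only if $N$ has no root in $K$. For $a\in K^{\times}$, the polynomial $M_{s,a}$ is exceptional if and only if $a$ is not an $(s-1)$-th power in $K$.
\end{prop}

\begin{proof}
In the first case, \eqref{e:sub} identifies $V$ with $B$, and $\Gamma$ acts as $\mu_e{:}\Gal(k/K)$. The map $b\mapsto b^e$ is a Galois-equivariant bijection from the $H$-orbits on $B\setminus\{0\}$ to the roots of $N$. The first statement follows.

For the second we use Proposition \ref{p:dih2}, and we apply the criterion to $\Lambda\cong V^*$. For $y=uw+u^sw'\in\Lambda$, let $Q(y)=u^{s+1}c$ be the product of its components in the two eigenspaces of $C$. As $\Gamma$ permutes these eigenspaces, we have $Q(\sigma y)=\sigma(Q(y))$ for all $\sigma\in\Gamma$. The $H$-orbits on $\Lambda\setminus\{0\}$ are the fibres of $Q$ over $c\F_s^{\times}$, which is the set of $(s-1)$-th roots of $a$. So there is a $\Gamma$-invariant orbit if and only if one of these roots lies in $K$.
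\end{proof}

\begin{proof}[Proof of Theorem \ref{t:exc}]
The polynomials in Cases 3 and 4 of Table \ref{tab} are exceptional by Proposition \ref{p:exc}. Up to equivalence over $K$, Cases 1 and 2 give precisely the exceptional polynomials of Type I (see \cite{FGS,Zieve}), and Case 5 consists of those of Type III. So all the stated compositions are exceptional.

Conversely, let $f$ be an indecomposable exceptional polynomial. If $f'=0$ then $f$ is equivalent to $X^p$. Otherwise, by the theorem of Fried, Guralnick and Saxl recalled in Section \ref{s:intro}, we may assume that $f$ is of Type II. Now apply Theorem \ref{t:main}. By the criterion above, $G$ is not $2$-transitive, so (i) or (ii) holds. Proposition \ref{p:exc} then shows that $f$ is equivalent over $K$ to a polynomial in Case 3 or 4.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ritt}]
The listed polynomials have solvable monodromy groups by Theorem \ref{t:main}, since ${\rm AGL}_2(3)$ is solvable. Conversely, if $G$ is solvable then it is affine of degree $n=p^r$, so Section \ref{s:main} applies with $K=k$. We may assume that we are in case (c) of Proposition \ref{p:tri} and that $n\ne9$. Then Remark \ref{r:1}(a) gives $H\leqs\GamL_1(n)$, noting that $\GL_2(2)=\GamL_1(4)$. An element of $\GamL_1(n)$ which induces a field automorphism of order $j>1$ has order at most $j(n^{1/j}-1)<n-1$. So $C=\GL_1(n)$ is normal in $H$, and Proposition \ref{p:cyc} or \ref{p:dih} applies.
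\end{proof}

\section{Nilpotent B-groups}\label{s:B}

In this section $p$ is a fixed prime, $n$ is sufficiently large and $R$ is a group of order $p^n$ and class at most two. Put $\epsilon=10^{-3}$ and let $d(R)$ be the minimal number of generators of $R$. We write ${\rm cp}(L)$ for the proportion of pairs in $L\times L$ which commute. Note that $h\mapsto[x,h]$ is a homomorphism $R\to R'$ for each $x\in R$.

\begin{defn}
The group $R$ is \emph{generic} if
\begin{itemize}
\item[{\rm (a)}] $|d(R)-2n/3|\leqs n/100$ and $|R'|\geqs p^{n/4}$;
\item[{\rm (b)}] $|R':L'|\leqs p^{\epsilon n}$ for every subgroup $L$ of order at least $p^{0.45n}$; and
\item[{\rm (c)}] ${\rm cp}(L)<p^{-2\epsilon n}$ for every such subgroup $L$.
\end{itemize}
\end{defn}

The first lemma refines the counting method of \cite{Higman}.

\begin{lem}\label{l:count}
There is an absolute constant $\delta_0>0$ such that at most $p^{(\frac{2}{27}-\delta_0)n^3}$ of the groups $R$ are not generic.
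\end{lem}

\begin{proof}
Let $x_1,\ldots,x_r$ generate $R$, where $r=d(R)$. The following data determine $R$: the abelian group $R'$; the kernel of the induced map $\mathbb{Z}^r\to R/R'$; the elements $x_1^{m_1}\cdots x_r^{m_r}\in R'$, as $(m_1,\ldots,m_r)$ runs through a fixed basis of this kernel; and the table of commutators $[x_i,x_j]$ with $i<j$. There are $p^{O(n^2)}$ choices for everything except the table. The number of tables is at most
\[
|R'|^{\binom r2}\leqs p^{r^2(n-r)/2}\leqs p^{2n^3/27},
\]
and the function $r^2(n-r)/2$ on $[0,n]$ attains its maximum only at $r=2n/3$. So if (a) fails, we save a positive multiple of $n^3$ in the exponent.

Now assume (a) and put $j=\lceil n/20\rceil$. Then $|\Phi(R)|\leqs p^{0.344n}$. So any subset of $R$ of size at least $p^{0.4n}$ contains $j$ elements which are independent modulo $\Phi(R)$, and these may be taken as $x_1,\ldots,x_j$.

If (b) fails for $L$, choose $x_1,\ldots,x_j$ in $L$. Their commutators lie in $L'$, which is one of $p^{O(n^2)}$ subgroups of $R'$. This saves $\epsilon n\binom j2-O(n^2)$ in the exponent.

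Finally, suppose (c) fails for $L$. Since ${\rm cp}(L)$ is the average of $1/|[x,L]|$ over $x\in L$, at least $\frac12p^{-2\epsilon n}|L|\geqs p^{0.4n}$ elements $x\in L$ satisfy $|[x,L]|\leqs2p^{2\epsilon n}$. Choose $x_1,\ldots,x_j$ among them. Each subgroup $[x_i,L]$ has at most $2\epsilon n+1$ generators. By listing these first, we see that the commutators of $x_1,\ldots,x_j$ can be chosen in at most $p^{(jn+j^2)(2\epsilon n+1)}$ ways. This replaces the factor $|R'|^{\binom j2}\geqs p^{\frac n4\binom j2}$ in our bound. The leading terms of the two exponents are $0.105\epsilon n^3$ and $n^3/3200$, and the first is smaller.
\end{proof}

\begin{lem}\label{l:prod}
Let $R$ be generic and let $R_0$ be a subgroup of index at most $p^{n/20}$. Then $R_0$ has no semiregular coordinatewise action on a product $\Delta_1\times\cdots\times\Delta_j$ with $j\geqs2$ and $|\Delta_i|=p^{n/j}$ for all $i$.
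\end{lem}

\begin{proof}
Suppose it has. Fix a point, and partition the coordinates into at most three sets of size at most $j/2$. For each set, take the subgroup of $R_0$ which fixes those coordinates of our point. These subgroups have order at least $p^{0.45n}$ and they intersect trivially. So (b) gives $|R'|\leqs p^{3\epsilon n}$, contrary to (a).
\end{proof}

\begin{lem}\label{l:form}
Let $R$ be a regular subgroup of ${\rm AGL}(V)$, where $V=\F_p^n$. If the linear parts of the elements of $R$ preserve a nondegenerate symmetric or alternating bilinear form, then $R$ is not generic.
\end{lem}

\begin{proof}
Suppose $R$ is generic. Write $x\in R$ as $v\mapsto\lambda_xv+v_x$, and let $P$ be the $p$-group formed by the $\lambda_x$. Let $W$ be a maximal $P$-invariant totally isotropic subspace and put $M=W^{\perp}/W$. If $P$ acted nontrivially on $M$, then $[M,P]$ would contain a nonzero fixed vector. This vector would be isotropic, contradicting maximality. So $P$ is trivial on $M$, and maximality now shows that $M$ is anisotropic. Hence $\dim W\geqs n/2-1$.

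The stabilizer $L$ of $W$ in $R$ is regular on $W$, so $|L|\geqs p^{0.45n}$. An element $x\in L$ acts on $V/W$ as $\lambda_x$, and it fixes the coset $h(W)$ if and only if $[x,h]\in L$. By (b), this holds for a proportion at least $p^{-\epsilon n}$ of the elements $h\in R$. Thus $\lambda_x-1$ has rank at most $\epsilon n$ on $V/W$. The same bound holds on $W$, since $W$ is dual to the quotient $V/W^{\perp}$ of $V/W$. Similarly, the central subgroup $L'$ acts trivially on $V/W$, so it acts on $W$ by translations.

For $x\in L$, let $L_x$ be the subgroup of elements $y\in L$ with $\lambda_yv_x=v_x$. As $v_x$ runs through $W$, the rank bound shows that the average of $|L_x|/|L|$ is at least $p^{-\epsilon n}$. Let $y\in L_x$ and write $xy=zyx$ with $z\in L'$. Evaluating at $0$ gives
\[
v_z=(\lambda_xv_y+v_x)-(\lambda_yv_x+v_y)=(\lambda_x-1)v_y.
\]
So for fixed $x$ there are at most $p^{\epsilon n}$ possibilities for $z$, and $|C_L(x)|\geqs p^{-\epsilon n}|L_x|$. Therefore ${\rm cp}(L)\geqs p^{-2\epsilon n}$, contrary to (c).
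\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
Let $R$ be a regular subgroup of a primitive group $G$ which is not $2$-transitive. Pyber and Shalev \cite{PS} show that there are $m^{O(\log m)}$ conjugacy classes of primitive groups of degree $m$, so there are $p^{O(n^2)}$ possibilities for $G$. Now $R$ is generated by $n$ elements of a Sylow $p$-subgroup of $G$. Hence the groups $G$ with $|G|_p\leqs p^{n^2/14}$ account for at most $p^{n^3/14+O(n^2)}$ groups $R$, and $\frac1{14}<\frac2{27}$. In view of Lemma \ref{l:count}, it remains to obtain a contradiction when $R$ is generic and
\begin{equation}\label{e:big}
|G|_p>p^{n^2/14}.
\end{equation}

First assume $G\leqs S_m\wr S_j$ in the product action, with $j\geqs2$ and $m^j=p^n$. If $j>n/20$ then $m<p^{20}$ and $|G|_p\leqs p^{mj}=p^{O(n)}$, contrary to \eqref{e:big}. If $j\leqs n/20$, then the kernel of the action of $R$ on the coordinates has index at most $p^j$, contrary to Lemma \ref{l:prod}.

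By \cite[Theorem 4]{BL}, any other primitive group with a nilpotent regular subgroup is $2$-transitive, or has degree $27$, or is affine. So $G=V{:}H$ is affine. Choose $q=p^b$ maximal such that $H\leqs\GamL_d(q)$, where $n=bd$. Since $|\GamL_d(q)|_p\leqs bp^{n^2/(2b)}$, the bound \eqref{e:big} gives $b\leqs7$, so $d$ is large. As $G$ is not $2$-transitive, $H$ does not contain ${\rm SL}_d(q)$. By Aschbacher's theorem \cite{Asch}, either $H$ lies in a member of one of the geometric collections $\mathcal{C}_1,\ldots,\mathcal{C}_8$, or it belongs to the collection $\mathcal{S}$ of irreducible groups which are almost simple modulo scalars (see \cite{KL}).

Irreducibility and the choice of $q$ exclude $\mathcal{C}_1$ and $\mathcal{C}_3$. In $\mathcal{C}_2$, the group $G$ preserves a product structure, and this case has been handled. In $\mathcal{C}_6$ and $\mathcal{C}_7$, the structure of the groups gives $|H|_p\leqs p^{O(n)}$. The same is true in $\mathcal{S}$ by a theorem of Liebeck \cite{Lie}, which states that modulo scalars, $H$ has order less than $q^{3d}$ or has socle $A_{d+1}$ or $A_{d+2}$. So these three collections are excluded by \eqref{e:big}. Let $P$ be the group of linear parts of $R$.

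In $\mathcal{C}_4$ we have $V=\F_q^{d_1}\otimes\F_q^{d_2}$ with $2\leqs d_1<d_2$. If $d_1\geqs3$ then $|G|_p\leqs p^{n^2/18+O(n)}$, so $d_1=2$. Then $P$ has a subgroup of index at most $bq$ which is linear and trivial on the first tensor factor. In $\mathcal{C}_5$, the subgroup $P\cap\GL_d(q)$ has index at most $b$ in $P$ and is defined over a proper subfield. In both cases, a subgroup of bounded index in $P$ preserves each summand in a decomposition of $V$ into at least two $\F_p$-subspaces of equal size. This contradicts Lemma \ref{l:prod}.

Finally, in $\mathcal{C}_8$ the group $H$ consists of semisimilarities of a nondegenerate symmetric, alternating or hermitian form $\beta$. Consider the $\F_p$-bilinear forms ${\rm Tr}_{\F_q/\F_p}(c\beta)$, where $c\in\F_q$, or $c\in\F_{\sqrt q}$ in the hermitian case. They make up an $\F_p$-space on which $P$ acts linearly, so $P$ fixes a nonzero member. This form is nondegenerate and either symmetric or alternating, which contradicts Lemma \ref{l:form}.
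\end{proof}

\begin{proof}[Proof of Corollary \ref{c:B}]
Put $n=\lfloor\log_2m\rfloor$. By \cite{Higman}, there are at least $2^{\frac2{27}n^3-O(n^2)}$ groups of order at most $m$. By Theorem \ref{t:B}, at most $n2^{(\frac2{27}-\delta)n^3}+O(1)$ of them are $2$-groups of class two which are not B-groups. The groups which are not $2$-groups of class two form a vanishing proportion by \cite{SX}, and the corollary follows.
\end{proof}

\end{document}
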